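\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\bdy}{\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PSL}{\operatorname{PSL}}

\begin{document}
\title{A closing theorem for maps of hyperbolic $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a measurable cocycle from a closed hyperbolic $3$--manifold group to an arbitrary countable group is a limit of homomorphisms defined on finite index subgroups. The only obstructions lie in bounded cohomology, in degrees $2$ and $3$. A companion theorem treats cusped manifolds. We deduce an approximate Kahn--Markovic theorem with a $3$--dimensional domain, for cocompact lattices in any locally compact second countable group. We also show that any cusped hyperbolic $3$--manifold has finite covers that map properly to any other, with degree asymptotic to the ratio of the volumes.
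\end{abstract}
\maketitle

\section{Introduction}\label{Sec:Intro}

Let $\Gamma$ be the fundamental group of a hyperbolic $3$--manifold, $Q$ a countable group, and $C$ a countable set of colors. A \emph{pattern} is a map $f\colon\Gamma\to Q\times C$, considered up to left multiplication by $Q$. The group $\Gamma$ acts on patterns by translation. A pattern has finite orbit exactly when it is equivariant under a \emph{virtual homomorphism}, that is, a homomorphism to $Q$ from a finite index subgroup of $\Gamma$. A \emph{random pattern} is an invariant probability measure $\mu$ on patterns. It \emph{closes up} if it is a weak limit of finitely supported invariant probability measures.

Averaging over $\mu$ defines a map $\mu^*\colon H_b^k(Q)\to H_b^k(\Gamma)$ on real bounded cohomology. Recall that a bounded class is \emph{exact} if it vanishes in ordinary cohomology.

\begin{theorem}\label{Thm:Main}
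Let $M=\HH^3/\Gamma$ be a closed orientable hyperbolic $3$--manifold. A random pattern $\mu$ closes up if and only if $\mu^*$ takes exact classes to exact classes in degrees $2$ and $3$.
\end{theorem}

Theorem~\ref{Thm:General} gives a version for cusped manifolds, with control of the peripheral subgroups.

Without colors, random patterns are the randomorphisms of Monod \cite{Monod}. They are the laws of measurable cocycles $c\colon\Gamma\times\Omega\to Q$ over probability measure preserving actions, via $f(x)=c(x^{-1},\omega)^{-1}$. If each $c(g,\cdot)$ takes finitely many values, then unbounded cochains can be averaged as well, and the condition in Theorem~\ref{Thm:Main} holds automatically. In general it can fail, as we will see shortly.

For trivial $Q$, Theorem~\ref{Thm:Main} says that periodic measures are dense among invariant measures on $C^\Gamma$. This follows from virtual fibering and work of Bowen and Tucker-Drob \cite{BTD}; see \cite{FLPS}. Their approximations satisfy the cocycle identity only away from a small set. Our task is to satisfy it everywhere.

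\subsection{Applications to lattices and mapping degrees}
Let $G$ be a locally compact second countable group, and $\Lambda\subset G$ a lattice. Say that a homomorphism $\rho\colon\Gamma\to G$ is \emph{virtually approximable in $\Lambda$} if the following holds for every finite set $F\subset\Gamma$, identity neighborhood $U\subset G$, and $\epsilon>0$. There are a finite index subgroup $\Gamma'$, a homomorphism $\rho'\colon\Gamma'\to\Lambda$, and a $\rho'$--equivariant map $\varphi\colon\Gamma\to G$ such that
\begin{equation}\label{Eq:Approx}
\varphi(x)^{-1}\varphi(xs)\in\rho(s)U\qquad\text{for all }s\in F,
\end{equation}
for all but a fraction $\epsilon$ of the cosets $\Gamma'x$.

\begin{theorem}\label{Thm:Lattices}
Let $M=\HH^3/\Gamma$ be an orientable hyperbolic $3$--manifold of finite volume.
\begin{enumerate}
\item If $M$ is closed, every homomorphism $\Gamma\to G$ is virtually approximable in every cocompact lattice of $G$.
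\item The inclusion $\Gamma\subset\PSL(2,\CC)$ is virtually approximable in a torsion-free lattice $\Lambda\subset\PSL(2,\CC)$ if and only if $M$ has cusps or $\Lambda$ is cocompact.
\end{enumerate}
\end{theorem}

For free groups, Bowen \cite{Bowen} proved the analogue of (1) with no exceptional cosets; see \cite{BowenWeak} for related results on surface groups. Kahn and Markovic \cite{KM} found nearly Fuchsian surface groups in all cocompact lattices of $\PSL(2,\CC)$. In the cusped case, closed quasi-Fuchsian surfaces were found by Masters--Zhang \cite{MZ} and Baker--Cooper \cite{BC}, and were shown to be ubiquitous by Cooper--Futer \cite{CF} and Kahn--Wright \cite{KW}. Theorem~\ref{Thm:Lattices} replaces the surface by a $3$--manifold. Mostow rigidity makes the exceptional cosets unavoidable, and $\rho'$ is generally not injective. In particular, we do not obtain $3$--manifold \emph{subgroups} of $\Lambda$.

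The Ehrenpreis conjecture, proved in \cite{KME}, says that any two closed hyperbolic surfaces have almost isometric finite covers. Analogues in dimension $3$ were asked about in \cite{FFM}. We prove one in terms of mapping degree.

\begin{theorem}\label{Thm:Degree}
Let $M,N$ be oriented hyperbolic $3$--manifolds of finite volume, both cusped or both closed. For every $\epsilon>0$, there are a finite cover $M'\to M$ and a proper map $f\colon M'\to N$ with
\[
(1-\epsilon)\vol(M')\;\le\;\deg(f)\vol(N)\;\le\;\vol(M').
\]
\end{theorem}

The second inequality is due to Gromov and Thurston. Sun constructed maps of nonzero degree from covers of $M$, in the closed case \cite{Sun1} and the cusped case \cite{Sun3}; see also Liu--Sun \cite{LS}. For closed manifolds, Derbez, Liu, Sun and Wang \cite{DLSW} obtained the first inequality with a positive constant depending on $M$ in place of $1-\epsilon$, building on work of Gaifullin \cite{Gai}.

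\subsection{Proof outline and organization}
We view a virtual homomorphism as a labelling of the edges of a finite cover by elements of $Q$. Section~\ref{Sec:Background} sets up this language and states the general closing theorem. Section~\ref{Sec:Surfaces} proves its analogue for surfaces.

In Section~\ref{Sec:Bulk}, we find a cover $M_2$ of $M$, a quasi-Fuchsian surface $\Sigma\subset M_2$, and a map from $M_2$ to a fibered manifold that kills the fibered class on the complement of $\Sigma$. The surface case then lets us label covers of a long stack $B$ of copies of $M_2$ cut along $\Sigma$. The labelled covers on the top and bottom of $B$ have almost the same statistics, but cannot be glued to each other.

Section~\ref{Sec:Spacer} builds a \emph{spacer} to go between them. Its size is independent of the length of $B$ and of the labels. The spacer combines two earlier ideas: Sun's replacement of $2$--cells by nearly geodesic surfaces \cite{Sun1}, and Gaifullin's use of covers of one fixed manifold to encode arbitrary cycles \cite{Gai}. The spacer can be used whenever a certain linear system has a non-negative solution. Section~\ref{Sec:Balance} finds that solution from the cohomological hypothesis, and Section~\ref{Sec:Apps} derives the applications.

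\section{Background}\label{Sec:Background}

All manifolds are oriented, and covers may be disconnected. Except in the geometric constructions of Section~\ref{Sec:Spacer}, we remove open horocusps, so that $M$ is compact with empty or toral boundary. Fix a basepoint $x_0$ in its interior. We abbreviate quasi-Fuchsian as QF.

\subsection{Covers and retractions}
By Agol \cite{Agol} and Wise \cite{Wise}, $M$ virtually fibers and every finitely generated subgroup of $\Gamma$ is separable. Hence a compact subset of a cover with finitely generated fundamental group embeds in an intermediate finite cover \cite{Scott}.

\begin{lemma}\label{Lem:Retract}
If $H\subset\Gamma$ is convex cocompact, some finite index subgroup of $\Gamma$ retracts onto $H$ by a homomorphism killing all its cusp subgroups.
\end{lemma}

\begin{proof}
Quotient $\Gamma$ by sufficiently deep finite index subgroups of its cusp groups, if there are any. The result is hyperbolic and virtually compact special \cite{Agol,Wise}, and $H$ embeds in it quasiconvexly \cite{AGM}. So $H$ is a virtual retract of the quotient \cite{HW}. Cusp groups have finite image, and $H$ is torsion-free.
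\end{proof}

Every even permutation is a commutator \cite{Ore}. Thus, if $F$ is a connected surface of positive genus, any $d$--fold cover of $\bdy F$ with even monodromy on each circle extends over $F$.

\subsection{Nearly geodesic surfaces with boundary}
We need one result from the theory of good pants.

\begin{theorem}[Liu--Markovic, Sun, Kahn--Wright]\label{Thm:Cap}
Let $M$ be a complete hyperbolic $3$--manifold of finite volume, and let $\theta,L>0$. There is $\epsilon>0$ such that the following holds for every compact $K\subset M$ and every sufficiently long closed geodesic $\gamma\subset K$ with $[\gamma]=0\in H_1(M;\ZZ)$. Suppose that $\gamma$ has a unit normal field $\nu$ turning at a constant rate, through a total angle of at most $\epsilon$.

Then there is a $\pi_1$--injective map $F\to M$, where $F$ is a compact surface with two boundary circles, each mapping to $\gamma$ with degree $+1$. Every component of $F$ has boundary and positive genus. Every essential arc in $F$ is homotopic to an orthogeodesic of length at least $L$, whose ends make angle less than $\theta$ with $\nu$.
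\end{theorem}

Here is how to read this from the literature. Two copies of $\gamma$ bound a good assembly of pants (and hamster wheels, if there are cusps), with prescribed feet and with all essential arcs combinatorially long. See \cite{LM}, \cite{Sun1} and \cite[Theorem 2.3]{LS} for closed manifolds, and \cite[Section 2.2]{Sun3} for cusped ones. The assertion about arcs holds in the Fuchsian model of the assembly, with $\nu$ the inward normal. It passes to $M$ by the local-to-global theorem of \cite[Section 2 and Appendix]{KW}, which compares frames along the cuffs with those of the model, with arbitrarily small distortion up to any fixed distance.

\subsection{Chains and the general closing theorem}
Let $C_*(Q)$ be the normalized real bar complex, with its $\ell^1$ norm. It is spanned by tuples $(q_0,\ldots,q_k)$ modulo left translation, where tuples with two equal consecutive entries are zero. Call a sequence of cycles \emph{negligible} if its terms eventually bound finite chains whose norms tend to $0$. Rational cycles then have such fillings with rational coefficients.

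We use two facts about $\ZZ^2$ from \cite{MM}. Its $\ell^1$--homology vanishes in positive degrees, and null-homologous cycles whose norms tend to $0$ are negligible. By the first fact, a relative cycle $y$ of $(M,\bdy M)$ of degree $k\ge2$ can be completed to an $\ell^1$--cycle $y-y'$, with $y'$ supported in $\bdy M$. Pairing with $y-y'$ gives the usual map $H^k_b(\Gamma)\to H^k(M,\bdy M)$.

\begin{definition}\label{Def:Unobstructed}
Let $\Acal$ be a finite family of subgroups of $Q$, each isomorphic to $\ZZ^2$, with trivial pairwise intersections. If $M$ is closed, we require $\Acal=\emptyset$. Set
\[
Z_2=\{w\in C_2(Q):\bdy w=0\},\qquad
Z_3=\Big\{w\in C_3(Q):\bdy w\in\bigoplus_{A\in\Acal}C_2(A)\Big\}.
\]
A random pattern $\mu$ is \emph{unobstructed} if, for $k=2,3$ and every bounded $k$--cochain $b$ vanishing on $Z_k$, the class $\mu^*b$ maps to $0\in H^k(M,\bdy M)$. (Such a $b$ vanishes on boundaries, so is a cocycle.)
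\end{definition}

\begin{theorem}\label{Thm:General}
Let $M$ be a hyperbolic $3$--manifold of finite volume. Every unobstructed random pattern closes up. The virtual homomorphisms involved can be chosen to send each cusp subgroup to the identity or into a conjugate of a member of $\Acal$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}, assuming Theorem~\ref{Thm:General}]
A cochain vanishing on all cycles is a coboundary. So the condition of Theorem~\ref{Thm:Main} makes $\mu$ unobstructed. Conversely, a finitely supported measure pulls back all cochains, hence preserves exactness. For a bounded cocycle $b$ and a finite cycle $y$, the number $\langle\mu^*b,y\rangle$ is weakly continuous in $\mu$. Thus limits preserve exactness too.
\end{proof}

Until the end of Section~\ref{Sec:Balance}, fix an unobstructed $\mu$.

\subsection{Labelled covers}
Let $X$ be a finite simplicial complex. A \emph{labelling} consists of a color for each vertex and a $Q$--valued $1$--cocycle on the edges. It defines a map to the classifying space $BQ$. It is \emph{trivial} on a subcomplex if all edge labels there equal $1$. Labellings pull back under simplicial maps, and a labelling of a subdivision induces one of $X$.

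A \emph{random labelling} of $X$ is a deck-invariant probability measure on labellings of the universal cover of each component. Two sequences of random labellings are \emph{asymptotic} if the total variation distance between their marginals on any finite subcomplex tends to $0$.

A \emph{labelled cover} is a finite combination, with positive rational weights, of finite covers of $X$ carrying labellings. Its \emph{mass} is the weighted sum of the degrees, assumed equal over all components of $X$. A labelled cover of mass $1$ defines a random labelling. A labelled cover of any finite cover of $M$ defines a finitely supported random pattern: choose a random preimage of $x_0$, and read labels and colors along lifted loops.

Let $L_k(X)$ be the chain group spanned by oriented $k$--simplices of $X$ together with a $Q$--valued cocycle on their edges, with the $\ell^1$ norm. If $X$ is a $k$--manifold, a labelled cover has a \emph{chain} in $L_k(X)$, which counts labelled simplices with their weights. A random labelling has a chain in the completion. After ordering vertices, a simplicial $i$--cochain $a$ on $X$ defines a bounded map $L_k(X)\to C_{k-i}(Q)$,
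\[
a\cdot(v_0,\ldots,v_k;\,q_0,\ldots,q_k)=a(v_0,\ldots,v_i)\,(q_i,\ldots,q_k),
\]
where $q_r^{-1}q_s$ is the label of $v_rv_s$. If $a$ is a cocycle, this commutes with $\bdy$ up to sign.

Similarly, a random labelling $\lambda$ sends a chain $y$ of tuples of vertices of the universal cover, modulo deck transformations, to an expected $\ell^1$--chain $\lambda_*y$ of $Q$. A \emph{relative cycle} will mean a finite chain of this kind whose boundary consists of tuples each lying in one boundary component of the universal cover.

\begin{lemma}\label{Lem:Folner}
Let $M_1\to M$ be a finite cover, triangulated with the preimages of $x_0$ as vertices. There are random labellings $\mu_j$ of $M_1$, inducing $\mu$ on the lifts of $x_0$, such that as $j\to\infty$:
\begin{enumerate}
\item each boundary edge has label $1$ with probability tending to $1$;
\item $\dist(\mu_{j*}y,Z_k)\to0$ for every relative cycle $y$ of degree $k=2,3$.
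\end{enumerate}
\end{lemma}

\begin{proof}
Extend a $\mu$--random pattern $f$ to all vertices of $\widetilde M$, using an equivariant retraction onto the lifts of $x_0$. Each boundary plane is tiled by fundamental domains for $\ZZ^2$. Group these into $j\times j$ squares, using a uniformly random translate of the grid, independently in each plane. Redefine $f$ on each square to equal its value at a corner. Label an edge $uv$ by $f(u)^{-1}f(v)$. This gives (1).

Let $b$ be a cochain of norm $1$ vanishing on $Z_k$. Complete $y$ to an $\ell^1$--cycle $y-y'$ as above. The bounded cocycle $\mu_j^*b$ represents the restriction of the class $\mu^*b$, so vanishes on $y-y'$. Hence $|\langle b,\mu_{j*}y\rangle|\le\|\mu_{j*}y'\|$. The right side tends to $0$ by dominated convergence, because $f$ is constant on any given boundary tuple with probability tending to $1$. The Hahn--Banach theorem gives (2).
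\end{proof}

\section{Closing up surfaces}\label{Sec:Surfaces}

We start with a well-known observation, in the spirit of \cite{Bowen}.

\begin{lemma}\label{Lem:Graph}
Every random labelling of a finite graph is a weak limit of labelled covers.
\end{lemma}

\begin{proof}
Replacing rare labels and colors by fixed ones, assume that only finitely many occur. The probabilities of labelled balls of radius $r$ satisfy finitely many integer linear equations: for adjacent centers, the two distributions agree on the overlap. Choose a nearby non-negative rational solution and clear denominators. Take that many vertices of each type, and match them along each edge so that overlaps agree. The ball about a vertex in the resulting cover is its type.
\end{proof}

\begin{proposition}\label{Prop:Surface}
Let $\Phi$ be a compact connected triangulated surface of genus at least $3$. Let $\lambda_j$ be random labellings such that each boundary edge has label $1$ with probability tending to $1$, and $\dist(\lambda_{j*}y,Z_2)\to0$ for every relative $2$--cycle $y$. Then $\lambda_j$ is asymptotic to a sequence of labelled covers that are trivial on $\bdy\Phi$.
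\end{proposition}

\begin{proof}
Let $\Phi_k$ be the $k$--fold cyclic cover dual to a non-separating closed curve, made of $k$ blocks. There is a map of pairs $p\colon(\Phi_{k+1},\bdy)\to(\Phi_k,\bdy)$ that is the identity on $k$ blocks, and collapses all the genus of the last block, and its part of $\bdy\Phi_{k+1}$, to one point. In particular, $p$ is constant on a one-holed genus $2$ surface $R$ in the interior of the last block. Subdivide to make $p$ simplicial, and pull back $\lambda_j$.

The surface $\Phi^\circ=\Phi_{k+1}\smallsetminus\operatorname{int}R$ collapses from $\bdy R$ onto a graph containing all the vertices and $\bdy\Phi_{k+1}$. Labelled covers of this graph extend uniquely to $\Phi^\circ$. By Lemma~\ref{Lem:Graph}, there are labelled covers of $\Phi^\circ$ asymptotic to $p^*\lambda_j$. They remain so after resetting the labels over $\bdy\Phi_{k+1}$ to $1$ on the graph.

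The proportion of edges over $\bdy R$ with non-trivial label tends to $0$. Moreover, the $1$--cycles in $C_1(Q)$ formed by these edges are negligible. Indeed, they bound the images in $C_2(Q)$ of the chains of our covers, and by hypothesis these images are at distance $o(1)$ from $Z_2$.

Clear denominators and double. We get a cover of some degree $d$, with even monodromy on $\bdy R$, whose boundary cycle has an integral filling by $o(d)$ triangles. Pairing the sides of these triangles and the non-trivial boundary edges shows that the circles over $\bdy R$ bound a surface in $BQ$ of total genus $o(d)$.

On the other hand, the cover of $\bdy R$ extends to a connected cover $R'\to R$: use one handle to write the monodromy as a commutator, and send both generators of the other handle to the same $d$--cycle. As $\chi(R')=-3d$, the genus of $R'$ exceeds $d$. So for large $j$, the map $\bdy R'\to BQ$ extends over $R'$. Homotope the extension to a labelling, and color it arbitrarily.

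This gives labelled covers of $\Phi_{k+1}$, hence of $\Phi$. On a fixed finite subcomplex of $\widetilde\Phi$, their marginals are within $O(1/k)+o(1)$ of those of $\lambda_j$. Now let $k$ grow slowly with $j$.
\end{proof}

\section{The bulk}\label{Sec:Bulk}

Fix $\epsilon>0$ and finitely many loops at $x_0$, called \emph{test loops}. To prove Theorem~\ref{Thm:General}, we must approximate the joint law of the labels along the test loops and the colors at their ends.

\begin{lemma}\label{Lem:Pinch}
There are connected finite covers $M_1,M_2$ of $M$, a map $p\colon(M_2,\bdy M_2)\to(M_1,\bdy M_1)$, and a properly embedded surface $\Sigma\subset M_2$ with the following properties.
\begin{enumerate}
\item $M_1$ fibers, with class $\phi\in H^1(M_1;\ZZ)$ and connected fiber $\Phi$ of genus at least $3$.
\item For all but a fraction $\epsilon$ of the preimages of $x_0$ in $M_2$, the map $p$ carries the lifts of the test loops at that point to lifts of the same loops.
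\item $\Sigma$ is dual to $p^*\phi$, and all its components are QF.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin in a fibered cover whose fiber has genus at least $3$. Its group contains a closed QF surface group $H$, by \cite{KM} or \cite{CF}. By Klein combination, some conjugate $H'$ generates with $H$ a convex cocompact free product. Lemma~\ref{Lem:Retract} and separability give a finite cover $M_0$ in which the corresponding surfaces $W,W'$ are disjointly embedded, with a retraction $r\colon M_0\to W$ that is null-homotopic on $W'$ and on $\bdy M_0$. The existence of $r$ shows that $W$ is non-separating.

Let $M_1\to M_0$ be a cover of large degree to which $W$ lifts. Cut $M_1$ along this lift, cut $M_0$ along $W$, and glue them crosswise. The result is a connected cover $M_2$ of $M_0$. Define $p$ to be the identity on the first part and $r$ on the second. Homotope $r$ near $\bdy M_0$ so that these tori go to a point of $\bdy M_1$. Then (1) holds, and (2) holds when the degree is large.

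The class $p^*\phi$ is nonzero, since $p$ has degree one. It vanishes on the closed QF surface $W'\subset M_2$, so it is not fibered. Among norm-minimizing dual surfaces whose components have negative Euler characteristic, choose $\Sigma$ with the most boundary circles. An accidental parabolic would give an essential annulus from $\Sigma$ to $\bdy M_2$, and surgery along it would add boundary circles without changing the norm or the class. So there are none. If a component were geometrically infinite, it would be a fiber or semi-fiber. All other components would be parallel to it, making $p^*\phi$ fibered or zero. Hence every component is QF.
\end{proof}

Triangulate so that $\Phi$ and $\Sigma$ are subcomplexes and the preimages of $x_0$ are vertices. Make $p$ simplicial by subdivision and a homotopy fixing those vertices. Let $\mu_j$ be as in Lemma~\ref{Lem:Folner}.

For $n\ge1$, let $\hat M$ be the $n$--fold cyclic cover of $M_2$ dual to $\Sigma$. The \emph{bulk} $B=B_n$ is $\hat M$ cut along one copy of $\Sigma$. Its boundary consists of a top and a bottom copy of $\Sigma$, and a part $\bdy_cB$ lying over $\bdy M_2$.

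\begin{proposition}\label{Prop:Bulk}
For each $n$, there are labelled covers $\Bcal_j$ of $B$, trivial on $\bdy_cB$ and asymptotic to the pullback of $\mu_j$.
\end{proposition}

\begin{proof}
The map $B\to M_1$ lifts to the infinite cyclic cover $\Phi\times\RR$. Join each of the finitely many vertices in its image to a vertex of $\Phi$ by an edge path, using paths in the boundary for boundary vertices. Enlarge the color of each vertex of $\Phi$ to record the labels of the paths ending there, and the colors at their other ends.

By Lemma~\ref{Lem:Folner}, we may apply Proposition~\ref{Prop:Surface} to the restriction of $\mu_j$ to $\Phi$, with these colors. In the resulting covers, reset the recorded labels of the boundary paths to $1$. This affects a proportion $o(1)$ of the vertices. Covers of $\Phi$ extend to $\Phi\times\RR$, and the recorded data determine a labelling over the image of $B$, trivial on the boundary. Pull this back to $B$.
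\end{proof}

\section{Spacers}\label{Sec:Spacer}

Let $T_0$ be the connected sum of $M_2$ and all the components of $\Sigma\times[0,1]$. Thus
\[
\bdy T_0=\bdy(\Sigma\times[0,1])\sqcup\bdy M_2,
\]
and the natural map $\bdy T_0\to M_2$ extends over $T_0$. Triangulate $T_0$, using the triangulation of $\Sigma$ on both ends. We arrange that the projection to $\Sigma$ is approximated by a simplicial map that is the identity on the ends, takes $\bdy\Sigma\times[0,1]$ to $\bdy\Sigma$, and collapses the summing spheres. Let $T$ be $T_0$ with a collar attached, triangulated by subdividing prisms. We identify $\bdy T$ with $\bdy T_0$.

\begin{definition}\label{Def:Balanced}
A labelled cover $\Bcal$ of $B$, trivial on $\bdy_cB$, is \emph{balanced} if there is a non-negative rational combination $w\in L_3(T)$ of positively oriented labelled tetrahedra, such that $\bdy w$ is the chain of a labelled cover of $\bdy T$ of the following form.
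\begin{enumerate}
\item Over $\Sigma\times\{0\}$ it is the top of $\Bcal$, and over $\Sigma\times\{1\}$ it is the bottom.
\item Over $\bdy\Sigma\times[0,1]$ it is trivial.
\item Each component over $\bdy M_2$ is trivial or has all its labels in one member of $\Acal$.
\end{enumerate}
Only the chain matters here, so the covers in (1) and (2) need not match along $\bdy\Sigma$.
\end{definition}

\begin{proposition}\label{Prop:Spacer}
There is an integer $m$ with the following property. For each $n$, there is a cover $M^*\to M_2$ of degree $2n+m$, containing two disjoint copies of $B$. For every balanced $\Bcal$ of mass $1$, some labelled cover of $M^*$ induces the same random labelling as $\Bcal$ on both copies. It sends each cusp group to the identity or into a conjugate of a member of $\Acal$.
\end{proposition}

The proof occupies this section. We construct an infinite volume cover $E$ of the complete manifold $M_2$, modeled on $T$. Tetrahedra become balls, triangles become bundles of $1$--handles, and the discs dual to edges become surfaces of positive genus. The genus allows the tetrahedra of $w$ to be glued in any order without creating branching.

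\subsection{Pieces and circuits}
Take the following covers of $M_2$, called \emph{pieces}. Each has a distinguished component of its conformal boundary.
\begin{itemize}
\item For each tetrahedron of $T$, a copy of $\HH^3$, with its sphere at infinity.
\item For each component $S\subset\Sigma$, two copies of $\HH^3/\pi_1S$. The copy for $S\times\{0\}$ has its upper boundary distinguished, and the copy for $S\times\{1\}$ its lower boundary. The lift of $S$ cuts each into an \emph{inner} half, containing the distinguished boundary, and an \emph{outer} half.
\item For each cusp of $M_2$, the manifold $\HH^3/\ZZ^2$, with its torus at infinity. We call the cusps of these pieces \emph{special}.
\end{itemize}
Triangulate each distinguished boundary (or a compact core of it) like the corresponding tetrahedron boundary or part of $\bdy T$. Every triangle of $T$ outside $\bdy\Sigma\times[0,1]$ now appears twice, with opposite orientations.

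Draw the dual graphs, so that their edges are $C^1$ concatenations of short circular arcs and meet at angles $2\pi/3$. Discard the edges dual to edges of $\bdy\Sigma\times[0,1]$. Regard the ends of all arcs as vertices. By subdividing, arrange that all half-edges carry the same number of vertices, with none at the midpoint of a dual edge. The two appearances of a triangle then carry isomorphic subdivided tripods, possibly with legs missing. This pairs the vertices, and matches the arcs at paired vertices.

Attach a $1$--handle for each pair of vertices. A \emph{circuit} is the closed curve obtained by running along an arc, through the handle at its end, out along the matching arc, and so on. Each circuit either encircles one edge of $T$, or consists of two matching arcs of a tripod. The union of the pieces and handles maps to $T$, hence to $M_2$. This map is homotopic to the covering projection on each piece, and is null-homotopic on each circuit.

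For a loxodromic $\gamma(z)=e^{\ell+i\tau}z$, a \emph{spiral of width $\theta$} is a set
\[
D_\gamma(\theta)=\{z:\ |\arg z-(\tau/\ell)\log|z|-c|<\theta\}.
\]
Its center line determines a normal field along the axis that turns at a constant rate.

\begin{claim}\label{Claim:Handles}
For every sufficiently small $\theta$ and every $\epsilon'>0$, the union of the pieces and handles can be realized as a cover $Y\to M_2$ with these properties. Each circuit is represented by a null-homologous loxodromic $\gamma$ with $|\tau|<\epsilon'$. For suitable spirals, the annuli $D_\gamma(2\theta)/\langle\gamma\rangle$ embed disjointly in the conformal boundary of $Y$, and are isotopic to neighborhoods of the circuits. The geodesics $\gamma$ can be made arbitrarily long while staying in a fixed compact subset of $M_2$.
\end{claim}

\begin{proof}
Choose $\theta$ so that the lunes of half-angle $4\theta$ about the arcs are embedded with disjoint interiors, even after a small perturbation of the graph. Let $\eta$ be much smaller than $\min(\theta,\epsilon')$ divided by the largest number of arcs in a circuit.

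Let $\Delta$ be the commutator subgroup of $\pi_1M_2$. It contains a loxodromic $h$ whose rotation angle generates an $\eta$--dense subgroup of the circle. Otherwise, a fixed power of every element would have real squared trace, contradicting the real Zariski density of $\Delta$.

Lift a pair of vertices to points $v,v'$ of the sphere at infinity. The homotopy class of the map to $M_2$ on their handle is described by some $g\in\pi_1M_2$. Since $\Delta$ acts minimally on the sphere, there are $a,b\in\Delta$ with $a(h^+)$ close to $v$ and $(bg)^{-1}(h^-)$ close to $v'$. Move the vertices to these points, changing directions of arcs by less than $\eta$. In fixed M\"obius coordinates $z,z'$ centered at $v,v'$, the element $t=ah^sbg$ has the form
\[
z=\delta/z',\qquad \delta=\lambda^s,
\]
where $\lambda$ is the multiplier of $h$ and $|\lambda|<1$. Matching arcs have equal angles between them, in opposite cyclic orders. So for arbitrarily large $s$, the map $t$ aligns all matching directions to within $O(\eta)$.

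Remove the half-spaces over the \emph{neck discs} $|z|,|z'|<\sqrt{|\delta|}$, and glue their boundaries by $t$. Doing this for all pairs gives a complete manifold $Y$ covering $M_2$. Since $t\in g\Delta$, the circuits remain null-homologous. Their geodesics consist of bounded paths and long paths near the geodesic of $h$, so they stay in a compact set as the exponents grow.

Develop a circuit into the sphere. The successive neck circles are nested about the fixed points of $\gamma$. At each end of an arc, one fixed point lies within $O(|\delta|)$ of the vertex, while the neck has radius $\sqrt{|\delta|}$. Put the fixed points at $0$ and $\infty$. Between two consecutive necks, $\arg z$ then equals the angle measured from the arc, plus a constant, up to an error $o(1)$. Consecutive constants differ by $O(\eta)$. Summing around the circuit gives $|\tau|<\epsilon'$. It also shows that a spiral of width $2\theta$ lies in the union of the $4\theta$--lunes, trimmed at the necks. These lunes are disjointly embedded, which proves the claim.
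\end{proof}

\subsection{Capping the circuits}
For $D=D_\gamma(\theta)$, let $D^\sharp$ be the union of the open half-spaces whose discs at infinity lie in $D$. Its complement $V$ is convex and contains a neighborhood of the axis. Rays perpendicular to the axis identify the region between $\bdy V$ and $D$ with $D\times[0,1]$, equivariantly. By Claim~\ref{Claim:Handles}, the regions $D^\sharp/\langle\gamma\rangle$ have disjoint uniform neighborhoods embedded in $Y$. If $\theta$ and the necks are small, they miss the copies of $\Sigma$.

For each circuit, let $F$ be given by Theorem~\ref{Thm:Cap}, with angle $\theta/2$, with $L$ large, and with the normal field of the spiral. To each boundary line of $\widetilde F$ there corresponds a translate of $V$. These translates are at least $L/3$ apart. Indeed, travel a distance $L/3$ along the orthogeodesic from one axis toward another. The perpendicular half-space beyond that point has a tiny disc at infinity, within angle $\theta/2$ of the center of the spiral. So this half-space misses the first translate of $V$, and the same holds from the other end.

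Remove the interiors of these translates from $\HH^3$ and divide by $\pi_1F$, for each component of $F$. Call the result the \emph{cap} $X_F$. The pair $(X_F,\bdy X_F)$ is homotopy equivalent to $(F,\bdy F)$, and $\bdy X_F$ consists of two copies of the open annulus $\bdy V/\langle\gamma\rangle$. The sum of their cores is null-homologous in $X_F$. By duality, there is a compactly supported map
\[
u\colon X_F\to\RR/\ZZ
\]
which, on each boundary annulus, depends only on the transverse coordinate and goes once around the circle.

Take two copies of $Y$, remove the regions $D^\sharp/\langle\gamma\rangle$, and glue in the caps, each with one annulus on either copy. The gluing surfaces are uniformly separated, so the result $E$ is complete. It maps to $M_2$ by a local isometry, hence is a cover. Its fundamental group is finitely generated.

Remove the outer halves of the QF pieces from $E$, and attach a copy of $B$ to each copy of $Y$ in their place. The top of $B$ is attached to the pieces for $\Sigma\times\{0\}$, and the bottom to those for $\Sigma\times\{1\}$. This gives another cover $E^*\to M_2$.

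\begin{claim}\label{Claim:Extend}
There is a set $K\subset E$, disjoint from the outer halves and compact apart from the special cusps, such that the following holds for all $n$. A multiple of any balanced $\Bcal$, placed on both copies of $B$, extends to a finite cover of $E^*$ with a map to $BQ$. The map is constant away from the preimage of $K$ and the copies of $B$. On the special cusps, it is given by Definition~\ref{Def:Balanced}(3).
\end{claim}

\begin{proof}
Clear denominators in $w$. Take one copy of $\HH^3$ for each labelled tetrahedron of $w$, counted with multiplicity. Take the covers of the other pieces prescribed by Definition~\ref{Def:Balanced}. By the condition on $\bdy w$, each labelling of a triangle occurs equally often over its two appearances. Match these occurrences arbitrarily, and attach all handles of that triangle accordingly. This defines a finite cover of $Y$. Double it, and use it on both copies of $Y$.

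The labels define a map to $BQ$ on each distinguished boundary. We take it to be constant outside a thin neighborhood of the dual graph, and to run along the label of an edge as one crosses the dual band. The discarded edges cause no trouble, since their labels are trivial. Extend the map over the balls, using $\pi_2BQ=0$, and as a product over the inner halves and the torus pieces. Matched triangles carry the same map, so it extends over the handles. After a homotopy, it agrees with the map on the covers of $B$.

On the conformal boundary, the map is now supported in annuli around the lifted circuits. We may take these to lie over the annuli $D/\langle\gamma\rangle$. On each, it crosses a single loop $q\in Q$, because matching preserves edge labels. Using the product regions $D\times[0,1]$, arrange the same on the annuli over $\bdy V/\langle\gamma\rangle$.

Fix a circuit and a label $q$. The annuli with label $q$ form the same cover of both boundary annuli of $X_F$, with even monodromy because we doubled. This cover extends over $X_F$, since $F$ has positive genus. On the extension, use the map $u$ followed by the loop $q$. All the supports above can be chosen over fixed subsets of $E$, independently of the labels.
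\end{proof}

\subsection{Passing to a finite cover}
\begin{proof}[Proof of Proposition~\ref{Prop:Spacer}]
Truncate $M_2$ so far out that $K$ meets the preimage of the horocusps only in the special cusps. Enlarge the truncated $K$ to a compact neighborhood, in the complement of the outer halves, that contains the four copies of $\Sigma$ and the special tori. By separability, it embeds in a finite cover $P\to M_2$. Let $m$ be the degree of $P$.

Cut $P$ along the four copies of $\Sigma$. For each copy of $Y$, glue the two outer sides to each other, and attach a copy of $B$ to the two inner sides. This is $M^*$. It contains the set $K^*\subset E^*$ formed by $K$ and both copies of $B$, compatibly with the maps to $M_2$.

Claim~\ref{Claim:Extend} gives a finite cover $X\to K^*$, of degree $d$ say, with a map to $BQ$ that is constant near the frontier. Since $X$ extends over $E^*$, its monodromy factors through the image of $\pi_1K^*$ in $\pi_1M_2$, on each component. By separability, there is a finite cover $M'\to M^*$ such that $X$ pulls back to a trivial cover of the preimage $K'$ of $K^*$.

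Each of the $d$ sections gives a map $K'\to BQ$, which extends to $M'$ as a constant. Homotope these maps to labellings, keeping the labels and colors over the copies of $B$. Their average has the same law over $B$ as $\Bcal$. Each boundary torus of $M'$ either covers a special torus or is mapped to a point.
\end{proof}

\section{Balancing}\label{Sec:Balance}

It remains to balance the covers from Proposition~\ref{Prop:Bulk}. First we reduce filling in $L_*(T_0)$ to filling in $C_*(Q)$.

\begin{lemma}\label{Lem:Fill}
Let $X$ be a compact triangulated $3$--manifold, and let $e_j\in L_2(X)$ be cycles with $\|e_j\|\to0$. If $a\cdot e_j$ is negligible for every cocycle $a$ on $X$, then $e_j$ is negligible in $L_*(X)$.
\end{lemma}

\begin{proof}
Let $P_*$ be the normalized chain complex of the simplicial set $X\times BQ$. Then $L_*(X)\subset P_*$ is spanned by the simplices that are non-degenerate in $X$. The Eilenberg--Zilber maps and homotopies are given by universal finite formulas, and $C_*(X)$ is finite dimensional. So $P_*$ is equivalent to $H_*(X)\otimes C_*(Q)$ through bounded maps and homotopies. The components of this equivalence are the maps $a\cdot{}$, for a basis of cohomology. Hence $e_j$ is negligible in $P_*$. It suffices to construct a bounded chain retraction $r\colon P_k\to L_k(X)$ for $k\le3$.

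For a nonempty finite set $J\subset Q$, let $L_*(X;J)$ be the complex of simplices of $X$ with vertices labelled in $J$. The kernel of its projection to $C_*(X)$ is acyclic in degrees at most $2$. To see this, split $\RR[J]=\RR q\oplus I$, with $q\in J$ and $I$ the augmentation kernel, and expand at every vertex. The kernel becomes a direct sum, over nonempty simplices $\sigma$, of $I^{\otimes|\sigma|}$ tensored with the quotient complex spanned by the simplices containing $\sigma$. That complex computes the local homology of $X$ at an interior point of $\sigma$, which vanishes below degree $3$.

Now construct $r$ inductively and $Q$--equivariantly, before dividing by left translation. We require it to commute with the projection to $C_*(X)$, and to take a simplex $s$ with label set $J$ into $L_*(X;J)$. If $s$ is non-degenerate in $X$, put $r(s)=s$. Otherwise $r(\bdy s)$ is a cycle in the above kernel, and we let $r(s)$ be a filling there. Since $|J|\le4$, only finitely many finite complexes occur, so the fillings can be chosen uniformly bounded.
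\end{proof}

\begin{proposition}\label{Prop:Balance}
Fix $n$. For large $j$, the cover $\Bcal_j$ becomes balanced after adding components of total mass $o(1)$.
\end{proposition}

\begin{proof}
Let $e_j\in L_2(\Sigma)$ be the chain of the top of $\Bcal_j$ minus that of the bottom. It is a cycle, as the labels on $\bdy\Sigma$ are trivial. Also $\|e_j\|\to0$, as the pullback of $\mu_j$ is defined on the uncut manifold $\hat M$.

Regard the chain of $\Bcal_j$ as an element $\nu_j\in L_3(\hat M)$. Let $a$ be a cocycle on $\hat M$ of degree $i=0$ or $1$. Then $a\cdot\nu_j$ is within $o(1)$ of $\mu_{j*}y$, where $y$ is the image in $M_1$ of the cap product of $a$ with the fundamental cycle. Lemma~\ref{Lem:Folner} gives
\begin{equation}\label{Eq:Near}
\dist(a\cdot\nu_j,\,Z_{3-i})\to0,\qquad\text{and we have}\qquad \bdy(a\cdot\nu_j)=\pm\,a\cdot e_j.
\end{equation}
These facts persist when we add components of mass $o(1)$ that are trivial on $\bdy_cB$.

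\smallskip
\noindent\textbf{Classes of degree one.}
We make $a\cdot e_j$ negligible for every $1$--cocycle $a$ on $\Sigma$. For coboundaries this follows from $\|e_j\|\to0$. For restrictions of cocycles on $\hat M$ it follows from \eqref{Eq:Near}. Let $a_1,\ldots,a_s$ be integral cocycles representing a basis for a complement to the image of $H^1(\hat M)$ in $H^1(\Sigma)$.

In the Mayer--Vietoris sequence
\[
H^1(B,\bdy_cB)\longrightarrow H^1(\Sigma,\bdy\Sigma)\longrightarrow H^2(\hat M,\bdy\hat M),
\]
the first map is the difference $\xi^+-\xi^-$ of the restrictions to top and bottom. The second is dual to restriction $H^1(\hat M)\to H^1(\Sigma)$. So there are integral cocycles $\xi_1,\ldots,\xi_s$ on $B$, vanishing on $\bdy_cB$, and an integer $\kappa>0$, with
\[
\langle a_i\cup(\xi_k^+-\xi_k^-),[\Sigma]\rangle=\kappa\,\delta_{ik}.
\]

For $q\in Q$, label each edge $x$ of $B$ by $q^{\pm\xi_k(x)}$. The contribution of this labelling to $a_i\cdot e_j$ is $\pm\kappa\delta_{ik}(1,q)$, plus the boundary of a chain whose norm is bounded independently of $q$. Indeed, it is the image of a fixed cycle in $C_1(\ZZ)$ under $1\mapsto q$. Cancel each term $\alpha(1,q)$ of $a_k\cdot e_j$ by adding such a labelling, with weight $|\alpha|/\kappa$ and the appropriate sign. The total added mass is $o(1)$, and afterward every $a_i\cdot e_j$ is negligible.

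\smallskip
\noindent\textbf{The class of degree zero.}
By \eqref{Eq:Near}, the cycle $1\cdot e_j$ differs by a negligible sequence from $\sum_{A\in\Acal}c_{A,j}$, with rational $c_{A,j}\in C_2(A)$. The members of $\Acal$ intersect trivially, so each $c_{A,j}$ is a cycle of norm $o(1)$.

If $\Acal\neq\emptyset$, then $M_2$ has a boundary torus. It admits labellings in $A$ of arbitrarily large degree and either sign. So there is a labelled cover $\tau_j$ of $\bdy M_2$, of the same mass as $\Bcal_j$ and trivial apart from mass $o(1)$, that contributes any prescribed rational classes in the groups $H_2(A)$. Inverting all labels does not change the degree. We give each labelling and its inverse equal weight, which makes $a\cdot\tau_j$ negligible for every $1$--cocycle $a$.

Let $z_j\in L_2(\bdy T_0)$ be the cycle described in Definition~\ref{Def:Balanced}, with $\tau_j$ over $\bdy M_2$. Let $w_j^0\in L_3(T_0)$ be the non-negative chain obtained by pulling back the top of $\Bcal_j$ to $\Sigma\times[0,1]$, and using trivial labels on the summand $M_2$. Then $z_j-\bdy w_j^0$ is $\pm e_j$ on $\Sigma\times\{1\}$, plus the difference between $\tau_j$ and the trivial labelling. Its norm tends to $0$.

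Choose $\tau_j$ to cancel the classes of the $c_{A,j}$. By amenability of the groups $A$, the cycle $1\cdot(z_j-\bdy w_j^0)$ is then negligible. We have already treated cocycles of degree $1$. Those of degree $2$ give zero, since $z_j-\bdy w^0_j$ projects to $0$ in $C_2(T_0)$. As $T_0$ is connected, Lemma~\ref{Lem:Fill} gives rational chains $u_j\in L_3(T_0)$ with
\[
\bdy(w_j^0+u_j)=z_j,\qquad\|u_j\|\to0.
\]

\smallskip
\noindent\textbf{Positivity.}
Extend $w_j^0+u_j$ over the collar by the product labelling on $z_j$. Its negative coefficients have total size at most $\|u_j\|$, and belong to tetrahedra with no vertex on $\bdy T$. Any such labelled tetrahedron extends to a labelling of $T$ that is trivial on $\bdy T$: write its labels as $f(v)^{-1}f(v')$, and set $f=1$ on all other vertices. Add these labellings with just enough weight to cancel the negative coefficients. The boundary changes by a multiple of the trivial labelling, of mass $o(1)$. Add the same multiple of the trivial labelling to $\Bcal_j$.
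\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:General}]
Given $\epsilon$ and the test loops, choose $M_2$ and $\Sigma$ by Lemma~\ref{Lem:Pinch}, and $m$ by Proposition~\ref{Prop:Spacer}. Choose $n$ so large that all but a fraction $2\epsilon$ of the preimages of $x_0$ in $M^*$ satisfy Lemma~\ref{Lem:Pinch}(2) and have their lifted test loops inside a copy of $B$.

Balance the covers of Proposition~\ref{Prop:Bulk}, rescale them to mass $1$, and extend them to $M^*$. At the preimages just described, the law along the test loops tends to that of $\mu$ as $j\to\infty$. For large $j$, the resulting finitely supported random pattern is therefore within $3\epsilon$ of $\mu$ on the test loops. Proposition~\ref{Prop:Spacer} supplies the condition on cusp subgroups.
\end{proof}

\section{Lattices and mapping degrees}\label{Sec:Apps}

Let $\rho\colon\Gamma\to G$ be a homomorphism and $\Lambda\subset G$ a lattice. Partition a Borel fundamental domain for $\Lambda\backslash G$ into countably many sets $G_i$. Choose points $g_i\in G_i$, with all the sets $g_i^{-1}G_i$ in a small identity neighborhood. For $g\in G$, define
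\[
f_g(x)=(\lambda,i)\quad\text{when}\quad g\rho(x)\in\lambda G_i.
\]
Haar measure on $\Lambda\backslash G$ then gives a random pattern $\mu$, with $Q=\Lambda$.

Any pattern $f(x)=(\lambda,i)$ determines a map $\varphi(x)=\lambda g_i$. If the partition is fine enough, \eqref{Eq:Approx} holds at $x=1$ for $\mu$--almost every pattern. This condition depends on finitely many coordinates. Hence $\rho$ is virtually approximable in $\Lambda$ whenever these random patterns close up.

\begin{lemma}\label{Lem:Haar}
Let $M=\HH^3/\Gamma$ and $N=\HH^3/\Lambda$ have finite volume, and let $\rho$ be the inclusion in $G=\PSL(2,\CC)$. Suppose that $M$ is cusped or $N$ is closed. Let $\Acal$ contain one subgroup for each cusp of $N$. Then $\mu$ is unobstructed, and $\mu^*$ takes the bounded volume class of $N$ to that of $M$.
\end{lemma}

\begin{proof}
By construction, $\mu^*$ is the transfer $H^k_b(\Lambda)\to H^k_{cb}(G)$ followed by restriction to $\Gamma$. We have $H^2_{cb}(G)=0$, while $H^3_{cb}(G)$ is spanned by the volume class \cite{Bloch,BM}. By \cite[Section 3]{BBI}, the transfer of $b\in H^3_b(\Lambda)$ is $\langle b,[N,\bdy N]\rangle/\vol(N)$ times the volume class. A cochain vanishing on $Z_3$ vanishes on the cusp subgroups and on a relative fundamental cycle of $N$. So its transfer is zero.
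\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Lattices}]
For (1), choose a relatively compact fundamental domain. Then the label of each loop takes only finitely many values. Thus $\mu^*$ is defined on all cochains and preserves exactness, and Theorem~\ref{Thm:Main} applies.

Sufficiency in (2) follows from Lemma~\ref{Lem:Haar} and Theorem~\ref{Thm:General}. For necessity, suppose that $M$ is closed and $\Lambda$ is not cocompact. Fix $o\in\HH^3$ and a fundamental cycle $y$ made of tuples in $\Gamma$. Given $\varphi$, consider the signed volume of the image of $xy$ under $g\mapsto\varphi(g)o$, averaged over the cosets $\Gamma'x$. This average is the volume of $\rho'$ divided by the index of $\Gamma'$, so it vanishes because $H_3(\Lambda)=0$. But volumes of geodesic tetrahedra are bounded and continuous. By \eqref{Eq:Approx}, the average is close to $\vol(M)$ when $F$ is large and $U,\epsilon$ are small. This is a contradiction.
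\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Degree}]
Let $b$ be the bounded volume class of $N$, and $y$ an $\ell^1$--cycle completing the relative fundamental cycle of $M$. By Lemma~\ref{Lem:Haar}, $\langle\mu^*b,y\rangle=\vol(M)$. This pairing is weakly continuous in $\mu$, by dominated convergence.

By Theorem~\ref{Thm:General}, some finite orbit of patterns therefore has pairing greater than $(1-\epsilon)\vol(M)$. It comes from a connected finite cover $M'$, of degree $d$ say, and a homomorphism $\pi_1M'\to\pi_1N$ taking cusp subgroups into cusp subgroups. By asphericity, this homomorphism is induced by a proper map $f\colon M'\to N$. The pairing for this orbit is
\[
\frac1d\,\langle f^*b,[M',\bdy M']\rangle=\frac{\deg(f)\vol(N)}{d}.
\]
Since $\vol(M')=d\vol(M)$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
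\bibitem{AGM} I. Agol, D. Groves and J. Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).
\bibitem{BC} M. Baker and D. Cooper, \emph{Finite-volume hyperbolic 3--manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. 15 (2015).
\bibitem{Bloch} S. Bloch, \emph{Higher regulators, algebraic $K$--theory, and zeta functions of elliptic curves}, CRM Monograph Series 11, 2000.
\bibitem{Bowen} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).
\bibitem{BowenWeak} L. Bowen, \emph{Weak forms of the Ehrenpreis conjecture and the surface subgroup conjecture}, arXiv:math/0411662.
\bibitem{BTD} L. Bowen and R. Tucker-Drob, \emph{On a co-induction question of Kechris}, Israel J. Math. 194 (2013).
\bibitem{BBI} M. Bucher, M. Burger and A. Iozzi, \emph{A dual interpretation of the Gromov--Thurston proof of Mostow rigidity and volume rigidity for representations of hyperbolic lattices}, arXiv:1205.1018.
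\bibitem{BM} M. Burger and N. Monod, \emph{On and around the bounded cohomology of $\mathrm{SL}_2$}, in Rigidity in dynamics and geometry, Springer, 2002.
\bibitem{CF} D. Cooper and D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3--manifolds}, Geom. Topol. 23 (2019).
\bibitem{DLSW} P. Derbez, Y. Liu, H. Sun and S. Wang, \emph{Positive simplicial volume implies virtually positive Seifert volume for 3--manifolds}, Geom. Topol. 21 (2017).
\bibitem{FFM} S. Francaviglia, R. Frigerio and B. Martelli, \emph{Stable complexity and simplicial volume of manifolds}, J. Topol. 5 (2012).
\bibitem{FLPS} R. Frigerio, C. L\"oh, C. Pagliantini and R. Sauer, \emph{Integral foliated simplicial volume of aspherical manifolds}, Israel J. Math. 216 (2016).
\bibitem{Gai} A. Gaifullin, \emph{Universal realisators for homology classes}, Geom. Topol. 17 (2013).
\bibitem{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
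\bibitem{KM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).
\bibitem{KME} J. Kahn and V. Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. 182 (2015).
\bibitem{KW} J. Kahn and A. Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. 170 (2021).
\bibitem{LM} Y. Liu and V. Markovic, \emph{Homology of curves and surfaces in closed hyperbolic 3--manifolds}, Duke Math. J. 164 (2015).
\bibitem{LS} Y. Liu and H. Sun, \emph{Virtual 1--domination of 3--manifolds}, Compos. Math. 154 (2018).
\bibitem{MZ} J. Masters and X. Zhang, \emph{Closed quasi-Fuchsian surfaces in hyperbolic knot complements}, Geom. Topol. 12 (2008).
\bibitem{MM} S. Matsumoto and S. Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. 94 (1985).
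\bibitem{Monod} N. Monod, \emph{An invitation to bounded cohomology}, Proceedings of the ICM, Vol. II, 2006.
\bibitem{Ore} O. Ore, \emph{Some remarks on commutators}, Proc. Amer. Math. Soc. 2 (1951).
\bibitem{Scott} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).
\bibitem{Sun1} H. Sun, \emph{Virtual domination of 3--manifolds}, Geom. Topol. 19 (2015).
\bibitem{Sun3} H. Sun, \emph{Virtual domination of 3--manifolds III}, arXiv:2210.00402.
\bibitem{Wise} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies 209, 2021.
\end{thebibliography}
\end{document}
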